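\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathsf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\inj}[2]{\left\|#1\right\|_{\mathcal I_{#2}}}
\newcommand{\fro}[1]{\|#1\|_{\mathrm F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}

\title{The Injective Norm of Sums of Random Tensors\\ Beyond the Volumetric Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

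\begin{document}
\maketitle

\begin{abstract}
We bound the expected $\ell_p$ injective norm of a Gaussian tensor of order $r$ and dimension $d$, with arbitrary covariance, by its variance parameters of order at most $\lceil r/2\rceil$. The inequalities of Bandeira, Gopi, Jiang, Lucca and Rothvoss and of Aden-Ali need all orders up to $r$. Our inequality contains the Non-Commutative Khintchine inequality. It determines the type-2 constant of the injective norm, up to a factor $\sqrt{\log d}$, whenever $p\ge 2\lceil r/2\rceil$; this was known for $p\ge2r$.

We prove the conjectured upper bound $d^{1/2-1/\max\{p,r\}}$ for that constant, up to the same factor, for every $p$ when $r$ is even and for every $r$ when $p=2$. The proofs encode the test vectors in coherent states and use Holevo's bound.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the size of a centered Gaussian tensor $T\in(\R^d)^{\otimes r}$ whose entries may be correlated in any way. Such a tensor is a series
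\begin{equation}\label{eq:series}
T=\sum_{k=1}^n g_kT_k
\end{equation}
with deterministic $T_k$ and independent standard Gaussians $g_k$. Throughout, $d,r\ge2$ and $2\le p\le\infty$, and size is measured by the \emph{$\ell_p$ injective norm}
\[
\inj{T}{p}=\sup_{\|x_1\|_p,\dots,\|x_r\|_p\le1}\ip{T}{x_1\otimes\cdots\otimes x_r}.
\]

When $r=p=2$ this is the operator norm of a matrix. The Non-Commutative Khintchine inequality of Lust-Piquard and Pisier \cite{LP86,LPP91} then determines $\E\inj T2$ up to a factor $\sqrt{\log d}$. For general $r$ and $p$, Bandeira, Gopi, Jiang, Lucca and Rothvoss \cite{BGJLR} proved a bound by a volume argument, related to earlier work of Lata{\l}a \cite{Lat06} for $p=2$. Aden-Ali \cite{Ade25} removed its logarithmic factor with the PAC-Bayesian lemma. In terms of the parameters $\sigma_{q,p}$ of Definition~\ref{def:sigma} below, the result is
\begin{equation}\label{eq:old}
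d^{\frac1p-\frac12}\,\E\inj Tp\ \lesssim_r\ \max_{1\le q\le r}\ \sigma_{q,p}^{\frac1q}\,\sigma_{0,p}^{1-\frac1q}.
\end{equation}
To our knowledge this is the best general bound so far. It gives the right power of $d$ in the type-2 constant only for $p\ge2r$, and for matrices it can lose $d^{1/4}$ against Non-Commutative Khintchine. Lucca \cite[Entry 8]{Open25} describes the obstruction at $p=2r$ as a volumetric barrier.

Better bounds are known under structural assumptions, notably for independent entries \cite{Boe24,DW26} and for adjacency tensors of hypergraph matchings \cite{KW04,BG17,BHKL24,JM24}. We go past the barrier with no assumption on the $T_k$.

\subsection{Main Results}

We begin with the consequence that is easiest to compare with earlier work.

\begin{defn}[Type-2 constant]
$\CC_{r,p}(d)$ is the least $C$ such that
$\E\inj{\sum_k\eps_kT_k}p^2\le C^2\sum_k\inj{T_k}p^2$
for every finite family $T_k\in(\R^d)^{\otimes r}$, where the $\eps_k$ are independent uniform signs.
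\end{defn}

Inequality \eqref{eq:old} gives $\CC_{r,p}(d)\lesssim_r d^{\frac12-\frac1{\max\{p,2r\}}}$. Conjecture 5.4 of \cite{BGJLR} predicts that, up to a power of $\log d$, one can replace $2r$ by $r$. It also raises a stronger possibility, that the truth is $d^{\frac12-\frac1p}$ for all $p$; this is Conjecture 16 of \cite{Open25}. We call these the \emph{weak} and the \emph{strong} conjecture.

\begin{thm}\label{thm:type}
If $r$ is even, or $p=2$, or $p\ge r+1$, then
\[
d^{\frac12-\frac1p}\ \le\ \CC_{r,p}(d)\ \lesssim_r\ d^{\frac12-\frac1{\max\{p,r\}}}\sqrt{\log d}.
\]
In the remaining case, $r$ odd and $2<p<r+1$, the same lower bound holds and $\CC_{r,p}(d)\lesssim_r d^{\frac12-\frac1{r+1}}\sqrt{\log d}$.
\end{thm}

The power of $d$ thus improves for every pair with $p<2r$, apart from the matrix case $r=p=2$, where it was known. For example, at $p=2$ it drops from $\frac13$ to $\frac16$ for $r=3$, and from $\frac38$ to $\frac14$ for $r=4$. The weak conjecture holds in the first three cases of the theorem, and the strong conjecture holds for $p\ge2\lceil r/2\rceil$.

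\begin{rem}[What is not proved]
For odd $r$ and $2<p<r+1$ our exponent exceeds that of the weak conjecture, by at most $\frac1{r(r+1)}$. For $p<2\lceil r/2\rceil$ we neither prove nor disprove the strong conjecture.
\end{rem}

Theorem~\ref{thm:type} follows from finer inequalities. For $S\subseteq[r]$ and $x=(x_1,\dots,x_r)$, let $A[x]_S$ be the tensor of order $|S|$ obtained from $A$ by inserting $x_i$ in each slot $i\notin S$.

\begin{defn}[Variance parameters]\label{def:sigma}
For $T$ as in \eqref{eq:series} and $0\le q\le r$, put
\[
\sigma_{q,p}^2=\max_{|S|=q}\ \sup_{\|x_1\|_p,\dots,\|x_r\|_p\le1}\ \sum_{k=1}^n\fro{T_k[x]_S}^2 .
\]
\end{defn}

The sum equals $\E\fro{T[x]_S}^2$, so the parameters depend only on the law of $T$. For symmetric tensors they are those of \cite{BGJLR}, by Lemma 3.1 there. We do not assume symmetry.

\begin{thm}[Main Theorem]\label{thm:main}
For every centered Gaussian tensor $T\in(\R^d)^{\otimes r}$ and every $2\le p\le\infty$,
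\begin{equation}\label{eq:main}
d^{\frac1p-\frac12}\,\E\inj Tp\ \lesssim\ r\sqrt{\log d}\ \max_{1\le q\le\lceil r/2\rceil}\ \sigma_{q,p}^{\frac1q}\,\sigma_{0,p}^{1-\frac1q}.
\end{equation}
\end{thm}

Compared with \eqref{eq:old}, all terms with $q>\lceil r/2\rceil$ are gone. The price is the factor $\sqrt{\log d}$, which is necessary for every $r$ (Section~\ref{sec:indep}). The range of $q$ is optimal for $r\le4$. Shortening it for any larger $r$ would improve the best lower bounds we know for locally decodable codes (Proposition~\ref{prop:ldc}).

Theorem~\ref{thm:main} treats an odd order like the next even one. In the Euclidean case a further argument removes this loss.

\begin{thm}[Euclidean case]\label{thm:euclid}
For every $r\ge2$ and every centered Gaussian tensor $T\in(\R^d)^{\otimes r}$,
\[
\E\inj T2\ \lesssim_r\ d^{\frac12-\frac1r}\sqrt{\log d}\ \sigma_{1,2}.
\]
\end{thm}

Conjecture 5.6 of \cite{BGJLR} asks for this with no power of $d$, and \eqref{eq:old} gives it with $d^{\frac12-\frac1{2r}}$.

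\subsection{Notation and Terminology}

Logarithms are natural. An unmarked norm is Euclidean for vectors and the operator norm for matrices, and $\fro\cdot$ is the Frobenius norm. The symbols $\lesssim$ and $\lesssim_r$ hide constants that are universal and that depend only on $r$, respectively. We regard tensors as multilinear forms.

A function $Q(v_1,\dots,v_t)$ of vectors in Euclidean spaces is \emph{multi-affine} if it is affine in each block $v_i$. For $S\subseteq[t]$, the tensor $\partial_SQ(v)$ is its derivative taken once in each block $i\in S$. Suppose that the blocks $\zeta_i$, $i\in G$, are independent with law $N(0,\nu_iI)$ and that the other blocks of $\zeta$ vanish. Expanding in orthogonal monomials gives $\E Q(v+\zeta)=Q(v)$ and
\begin{equation}\label{eq:expand}
\E\,Q(v+\zeta)^2=\sum_{S\subseteq G}\Big(\prod_{i\in S}\nu_i\Big)\fro{\partial_SQ(v)}^2 .
\end{equation}

\subsection{Overview of Techniques}

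Aden-Ali's proof of \eqref{eq:old} adds Gaussian noise to all $r$ test vectors. The bound is the square root of the information left in the noisy vectors, times the standard deviation of the perturbed form. By \eqref{eq:expand}, the latter involves every $\sigma_{q,p}$.

Our main tool, Theorem~\ref{thm:smooth}, says that one may split the variables into two groups and perturb \emph{one group at a time}. We replace the noisy vectors by a coherent state. One group of variables is read by annihilation operators and the other by creation operators. A coherent state is an eigenvector of the annihilation operators, so their group contributes no noise. For the adjoint operator the two groups exchange roles.

Several ideas here come from earlier work.
\begin{itemize}
\item Lemma~\ref{lem:nayak} is Nayak's entropy argument for quantum random access codes \cite{Nay99}, with variances in place of success probabilities. Links between that argument and matrix inequalities appear in \cite{BRW08,HRS22}.
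\item Using many copies of a quantum state to halve a degree goes back to Kerenidis and de Wolf \cite{KW04}. Related matrix lifts are used by Bri\"et and Gopi \cite{BG17} for polynomials given by hypergraphs of bounded degree, and in the Kikuchi and bosonic methods for tensor PCA \cite{WEM19,Has20}.
\item For odd orders we use the Cauchy--Schwarz trick familiar from lower bounds for codes \cite{AGKM23,BHKL24}. Those proofs must deal with sets of vertices that lie in too many hyperedges, and \cite{AGKM23,JM24} introduce new variables for them. A general tensor has no hyperedges. We get our new variables from a regularized least squares problem (Lemma~\ref{lem:correct}).
\end{itemize}
The proofs are operator theoretic, so they do not address the request in \cite{BGJLR} for a geometric proof of Non-Commutative Khintchine.

\subsection{Warm-Up: Orders Four and Three}

This subsection is informal. Let $p=2$ and $\sigma_{1,2}=1$, so that $\sigma_{q,2}^2\le d^{q-1}$. Noise of variance $1/m$ per coordinate leaves about $m$ bits of information, up to a logarithm. We get a bound near $\sqrt m$ as long as the perturbed form has bounded variance.

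For $r=4$, perturbing all four vectors adds variance $d^3/m^4$. This forces $m=d^{3/4}$ and gives $d^{3/8}$. Perturbing two at a time adds only $d/m^2$, which allows $m=d^{1/2}$ and gives $d^{1/4}$.

For $r=3$ one group still has two vectors. However, the best third vector is parallel to $T[x,y,\cdot]$, so we can work with $\ip{T[x,y,\cdot]}{T'[x',y',\cdot]}$, where $T'$ is an independent copy of $T$. Perturbing $x$ and $x'$ adds variance about $d/m^2$ to a quantity whose target size is $m$ and which may therefore have variance $m$. This suggests $m=d^{1/3}$ and the bound $d^{1/6}$. For larger odd $r$, the noise from $T'$ can be much larger at the maximizer than at a fixed point. Most of Section~\ref{sec:odd} is spent correcting for this.

\section{Applications of Our Results}

\subsection{The Independent Entry Model}\label{sec:indep}

Take $T=\sum_{i=1}^dg_ie_i^{\otimes r}$ and $p=2$. Then $\sigma_{q,2}=1$ for $q<r$ and $\sigma_{r,2}=\sqrt d$. The right side of \eqref{eq:old} is $d^{1/(2r)}$, while Theorem~\ref{thm:main} gives $\sqrt{\log d}$. This is the true order, since $\inj T2=\max_i|g_i|$. In particular the logarithm in \eqref{eq:main} cannot be dropped.

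More generally, the bound of \cite[Theorem 2.1]{BGJLR} for independent entries is obtained by estimating each $\sigma_{q,p}$. Inserting the same estimates in \eqref{eq:main} removes its terms with $q>\lceil r/2\rceil$, at the cost of a factor $\sqrt{\log d}$. This is of interest for $p>2$. For $p=2$ the model is now completely understood \cite{DW26}.

\subsection{Matrices and Matching Matrices}

For $r=2$ only the term $q=1$ remains, and we obtain an $\ell_p$ form of Non-Commutative Khintchine.

\begin{cor}\label{cor:matrix}
For $A_1,\dots,A_n\in\R^{d\times d}$ and $2\le p\le\infty$,
\[
\E\Big\|\sum_kg_kA_k\Big\|_{\mathcal I_p}\lesssim d^{\frac12-\frac1p}\sqrt{\log d}\ \max\Big\{\Big\|\sum_kA_k^{\mathsf T}A_k\Big\|_{\mathcal I_p},\Big\|\sum_kA_kA_k^{\mathsf T}\Big\|_{\mathcal I_p}\Big\}^{\frac12}.
\]
\end{cor}

\begin{proof}
We have $\sum_k\|A_kx\|^2=\ip x{\sum_kA_k^{\mathsf T}A_kx}$, and likewise for the transposes. So the maximum is at least $\sigma_{1,p}^2$.
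\end{proof}

Suppose that the $A_k$ are adjacency matrices of matchings, and let $\Delta$ be the degree vector of their union, counted with multiplicity. Then $\sum_kA_k^2=\operatorname{diag}(\Delta)$, and the corollary reads
\[
d^{\frac1p-\frac12}\,\E\Big\|\sum_kg_kA_k\Big\|_{\mathcal I_p}\lesssim\sqrt{\log d}\ \|\Delta\|_{p/(p-2)}^{1/2}.
\]
Section 2.2 of \cite{BGJLR} gives two incomparable bounds for this model. Up to constants, the present one is at least as good as both. For one this is H\"older's inequality, and for the other it is the last step in the proof of their Theorem 2.4.

\section{Preliminaries}

\subsection{Variance Parameters and Tensor Norm Inequalities}

We use the following consequence of Praciano-Pereira's multilinear Hardy--Littlewood inequality \cite{Pra81}; see \cite[Corollary 3.3]{BGJLR}.

\begin{fact}\label{fact:HL}
A tensor $A$ of order $q\ge1$ satisfies $\fro A\lesssim_q d^{\max\{q/p-1/2,\,0\}}\inj Ap$.
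\end{fact}

For $p=2$, summing over fibers gives this with constant one: $\fro A^2\le d^{q-1}\inj A2^2$.

\begin{lemma}\label{lem:params}
Let $1\le q\le r$ and $\tau^2=\sum_k\inj{T_k}p^2$. Then
\begin{enumerate}
\item[(a)] $\sigma_{0,p}\le d^{\frac12-\frac1p}\sigma_{1,p}$;
\item[(b)] $\sigma_{0,p}\le\tau$ and $\sigma_{q,p}\lesssim_rd^{\max\{q/p-1/2,\,0\}}\tau$;
\item[(c)] $\sigma_{q,2}^2\le d^{q-1}\sigma_{1,2}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Cauchy--Schwarz in one slot and use $\|x\|_2\le d^{\frac12-\frac1p}\|x\|_p$. For (b), note that $\inj{T_k[x]_S}p\le\inj{T_k}p$ and apply Fact~\ref{fact:HL}. For (c), insert standard basis vectors in $q-1$ of the slots of $S$. Each of the $d^{q-1}$ choices contributes at most $\sigma_{1,2}^2$.
\end{proof}

\subsection{Entropy}

A \emph{state} is a positive semidefinite operator of finite rank and trace one on a real Hilbert space. Its entropy is $\HH(\rho)=-\Tr\rho\log\rho\ge0$. We write $H$ for Shannon entropy. The \emph{diagonal} of $\rho$ in an orthonormal basis $(e_i)$ is the probability distribution $i\mapsto\ip{e_i}{\rho e_i}$. By concavity of $-x\log x$, the Shannon entropy of any diagonal is at least $\HH(\rho)$.

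\begin{fact}[Holevo's bound \cite{Hol73}; see {\cite[Theorem 12.1]{NC00}}]\label{fact:holevo}
Let $\rho_+,\rho_-$ be states on a finite-dimensional space, with average $\rho$. Let $\mu_+,\mu_-,\mu$ be the diagonals of these three states in one orthonormal basis. Then
\[
H(\mu)-\tfrac12H(\mu_+)-\tfrac12H(\mu_-)\ \le\ \HH(\rho)-\tfrac12\HH(\rho_+)-\tfrac12\HH(\rho_-).
\]
\end{fact}

\subsection{Coherent States}

We recall the standard formalism. Let $\N=\{0,1,\dots\}$. On the rapidly decreasing sequences in $\ell_2(\N^D)$, define $(a_i\phi)(\alpha)=\sqrt{\alpha_i+1}\,\phi(\alpha+e_i)$, and let $a_i^*$ be the formal adjoint. These operators preserve rapid decrease and satisfy $[a_i,a_{i'}]=[a_i^*,a_{i'}^*]=0$ and $[a_i,a_{i'}^*]=\mathbf 1_{i=i'}$. The \emph{coherent state} at $v\in\R^D$ is the unit vector
\[
\psi_v(\alpha)=e^{-\|v\|^2/2}\,\frac{v^\alpha}{\sqrt{\alpha!}} .
\]
It satisfies $a_i\psi_v=v_i\psi_v$.

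\begin{lemma}\label{lem:coherent}
\begin{enumerate}
\item[(a)] Let $Q$ be a real polynomial on $\R^D$ of degree at most one in each coordinate, and let $\zeta\sim N(0,I_D)$. Then $\ip{\psi_v}{Q(a^*)\psi_v}=Q(v)$ and $\|Q(a^*)\psi_v\|^2=\E\,Q(v+\zeta)^2$.
\item[(b)] If $\rho$ is a finite convex combination of states $\psi_v\psi_v^{\mathsf T}$ with $\|v\|^2\le L$, then $\HH(\rho)\le L\log(e+eD/L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The operators $b_i=a_i-v_i$ obey the same commutation relations as the $a_i$, and $b_i\psi_v=0$. Hence the vectors $(b^*)^\alpha\psi_v$ with $\alpha\in\{0,1\}^D$ are orthonormal. By Taylor's formula, $Q(a^*)\psi_v=\sum_{\alpha\in\{0,1\}^D}\partial^\alpha Q(v)\,(b^*)^\alpha\psi_v$. Both claims follow, the second by \eqref{eq:expand}.

(b) The distribution $\psi_v(\alpha)^2$ is a product of Poisson laws with total mean $\|v\|^2$. So the diagonal $\mu$ of $\rho$ has $\E_\mu|\alpha|\le L$. Compare it with the distribution $\pi(\alpha)=(1-\lambda)^D\lambda^{|\alpha|}$, where $\lambda=L/(L+D)$:
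\[
\HH(\rho)\le H(\mu)\le-\E_\mu\log\pi\le D\log(1+L/D)+L\log(1+D/L).
\]
The first term on the right is at most $L$.
\end{proof}

\section{Proof of Main Results}

Section~\ref{sec:smooth} proves the smoothing inequality, and Section~\ref{sec:mainproof} deduces Theorem~\ref{thm:main} from it. Section~\ref{sec:odd} proves Theorem~\ref{thm:euclid}, and Section~\ref{sec:typeproof} proves Theorem~\ref{thm:type}.

\subsection{Smoothing One Group at a Time}\label{sec:smooth}

The first lemma is a Khintchine inequality in which the variance is evaluated only on the test vectors. This matters because the operators we use are large on other vectors.

\begin{lemma}\label{lem:nayak}
Let $A_1,\dots,A_n$ be symmetric operators on a finite-dimensional Euclidean space. Let $\eps$ be uniform on $\{\pm1\}^n$, let $\phi=\phi(\eps)$ be a unit vector, and put $\rho=\E\,\phi\phi^{\mathsf T}$. Then
\[
\E\sum_k\eps_k\ip\phi{A_k\phi}\ \le\ \sqrt{2\HH(\rho)}\ \Big(\E\sum_k\|A_k\phi\|^2\Big)^{1/2}.
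\]
\end{lemma}

\begin{proof}
Let $\rho_k=\E[\phi\phi^{\mathsf T}\mid\eps_1,\dots,\eps_k]$. Fix $k$ and condition on $\eps_1,\dots,\eps_{k-1}$. Then $\rho_k$ takes two values $\rho_\pm$, according to the sign $\eps_k$, and their average is $\rho_{k-1}$. Use an eigenbasis of $A_k$, with eigenvalues $\lambda_i$. Let $\mu$ be the diagonal of $\rho_{k-1}$, and write the diagonals of $\rho_\pm$ as $\mu(i)(1\pm b_i)$ with $|b_i|\le1$.

The conditional mean of $\eps_k\ip\phi{A_k\phi}$ is
\[
\tfrac12\Tr A_k(\rho_+-\rho_-)=\sum_i\lambda_i\mu(i)b_i\le\big(\Tr A_k^2\rho_{k-1}\big)^{1/2}\Big(\sum_i\mu(i)b_i^2\Big)^{1/2}.
\]
Since $b^2\le(1+b)\log(1+b)+(1-b)\log(1-b)$, the sum $\sum_i\mu(i)b_i^2$ is at most twice the left side in Fact~\ref{fact:holevo}. Remove the conditioning and apply Cauchy--Schwarz:
\[
\E\,\eps_k\ip\phi{A_k\phi}\le\big(\E\|A_k\phi\|^2\big)^{1/2}\big(2\E\HH(\rho_{k-1})-2\E\HH(\rho_k)\big)^{1/2}.
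\]
Sum over $k$ and apply Cauchy--Schwarz again. The entropy differences telescope to at most $\HH(\rho)$.
\end{proof}

\begin{thm}[Smoothing inequality]\label{thm:smooth}
Let $P_1,\dots,P_n$ be real multi-affine functions of $t$ blocks $v=(v_1,\dots,v_t)$ of total dimension $D$. Let $\kappa_1,\dots,\kappa_t>0$, and let $\U$ be a nonempty set on which $\|v_i\|\le\kappa_i$ for all $i$. Fix $m\ge1$ and a partition $[t]=G_1\sqcup G_2$. For $j=1,2$, let $\zeta^{(j)}$ have independent blocks of law $N(0,\frac{\kappa_i^2}mI)$ for $i\in G_j$, and zero blocks elsewhere. Then
\[
\E\sup_{v\in\U}\sum_kg_kP_k(v)\ \le\ \sqrt{2tm\log(e+eD/t)}\ \max_{j=1,2}\ \sup_{v\in\U}\Big(\sum_k\E\,P_k(v+\zeta^{(j)})^2\Big)^{1/2}.
\]
\end{thm}

\begin{proof}
By continuity we may assume that $\U$ is finite. After rescaling the blocks we may assume that $\kappa_i^2=m$ for all $i$. Then $\|v\|^2\le tm$ on $\U$, and the noise coordinates are standard Gaussians.

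Choose orthonormal coordinates in each block. Let $B_k$ be the operator obtained from $P_k$ by substituting creation operators $a^*$ for the coordinates in $G_1$ and annihilation operators $a$ for those in $G_2$. The two groups use disjoint sets of coordinates, so all the substituted operators commute. With the evident notation,
\[
B_k\psi_v=P_k(a^*_{G_1},v_{G_2})\psi_v,\qquad B_k^*\psi_v=P_k(v_{G_1},a^*_{G_2})\psi_v .
\]
Lemma~\ref{lem:coherent}(a) now gives
\[
\ip{\psi_v}{B_k\psi_v}=P_k(v),\qquad\|B_k\psi_v\|^2=\E P_k(v+\zeta^{(1)})^2,\qquad\|B_k^*\psi_v\|^2=\E P_k(v+\zeta^{(2)})^2 .
\]
Let $A_k$ be the compression of $\frac12(B_k+B_k^*)$ to the finite-dimensional span of $\{\psi_v:v\in\U\}$. For $v\in\U$ we have $\ip{\psi_v}{A_k\psi_v}=P_k(v)$ and $\|A_k\psi_v\|^2\le\frac12(\|B_k\psi_v\|^2+\|B_k^*\psi_v\|^2)$.

For each sign vector $\eps$, choose $v(\eps)\in\U$ maximizing $\sum_k\eps_kP_k(v)$, and apply Lemma~\ref{lem:nayak} to $\phi=\psi_{v(\eps)}$. By Lemma~\ref{lem:coherent}(b) and $m\ge1$, the entropy is at most $tm\log(e+eD/t)$. This proves the inequality with signs in place of Gaussians.

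Finally, replace each $P_k$ by $N$ copies of $P_k/\sqrt N$. The right side does not change. As $N\to\infty$, the left side tends to the Gaussian expectation by the central limit theorem, because the supremum is a Lipschitz function of coefficients with bounded second moments.
\end{proof}

\subsection{Proof of the Main Theorem}\label{sec:mainproof}

Write $\sigma_q=\sigma_{q,p}$, $r'=\lceil r/2\rceil$ and $\kappa=d^{\frac12-\frac1p}$. We may assume $\sigma_0>0$, since otherwise $T=0$. Put
\[
\Lambda=\max_{1\le q\le r'}(\sigma_q/\sigma_0)^{1/q},\qquad m=r'\kappa^2\Lambda^2 .
\]
Lemma~\ref{lem:params}(a) shows that $m\ge1$.

Apply Theorem~\ref{thm:smooth} to $P_k(x)=T_k[x_1,\dots,x_r]$ on the product of $r$ unit balls of $\ell_p^d$. All radii can be taken equal to $\kappa$. Split the slots into two groups of size at most $r'$. We have $\partial_SP_k(x)=T_k[x]_S$, so \eqref{eq:expand} gives, for either group,
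\[
\sum_k\E P_k(x+\zeta^{(j)})^2\le\sum_{q=0}^{r'}\binom{r'}q\Big(\frac{\kappa^2}m\Big)^q\sigma_q^2\le\Big(1+\frac1{r'}\Big)^{r'}\sigma_0^2\le e\sigma_0^2 .
\]
Hence $\E\inj Tp\le\sqrt{2e\,rr'\log(e+ed)}\ \kappa\Lambda\sigma_0$, which is \eqref{eq:main}.\qed

\subsection{The Euclidean Case}\label{sec:odd}

By Lemma~\ref{lem:params}(a) and (c), we have $\sigma_{q,2}^{1/q}\sigma_{0,2}^{1-1/q}\le d^{\frac12-\frac1{2q}}\sigma_{1,2}$. For even $r$, Theorem~\ref{thm:euclid} therefore follows from Theorem~\ref{thm:main}.

For the rest of this subsection let $r=2s+1$ and normalize $\sigma_{1,2}=1$. Both sides of Theorem~\ref{thm:euclid} depend only on the law of $T$, so we may assume $n\le d^r$. Set
\[
m=d^{1-\frac2r},\qquad\delta=d^{-\frac1r},\qquad L=\sqrt{m\log d}.
\]
These choices give
\begin{equation}\label{eq:numbers}
d\delta^2=m\ge1,\qquad m^{-q}d^{q-1}\le\delta\quad\text{for }1\le q\le s .
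\end{equation}
Let $\B$ be the product of $2s$ Euclidean unit balls of $\R^d$. For $u=(x_1,\dots,x_{2s})$ and $g\in\R^n$, define
\[
F_k(u)=T_k[x_1,\dots,x_{2s},\cdot\,]\in\R^d,\qquad F_g=\sum_kg_kF_k,\qquad M(g)=\sup_{u\in\B}\|F_g(u)\| .
\]
Then $M(g)=\inj T2$, and our goal is $\E M(g)\lesssim_rL$.

Put $I_1=\{1,\dots,s\}$ and $I_2=\{s+1,\dots,2s\}$. Let $\omega_j$ be a perturbation of $u$ with independent $N(0,1/m)$ entries in the slots of $I_j$ and zeros elsewhere. Primes denote independent copies. Define the $d\times d$ matrices
\[
V(u)=\sum_kF_k(u)F_k(u)^{\mathsf T},\qquad\Sigma_j(u)=\E\,V(u+\omega_j),\qquad N_j(u)=\Sigma_j(u)-V(u).
\]

\begin{lemma}[Noise estimates]\label{lem:noise}
Let $u\in\B$ and $j\in\{1,2\}$.
\begin{enumerate}
\item[(a)] $\Tr V(u)\le1$ and $0\preceq N_j(u)\preceq2^s\delta I$. Consequently
\[
\|\Sigma_j(u)\|\lesssim_r1,\qquad\Tr\Sigma_j(u)\lesssim_rm/\delta,\qquad\Tr\Sigma_j(u)^2\lesssim_rm .
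\]
\item[(b)] $\E\,\Sigma_j(u+\omega_j')\preceq2^s\Sigma_j(u)$.
\item[(c)] Every real multi-affine function $Q$ of $u$ satisfies $\E\,Q(u+\omega_j)^2\le2^s\sup_\B Q^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
First, $\Tr V(u)=\sum_k\|F_k(u)\|^2\le\sigma_{1,2}^2=1$. For a unit vector $z$, \eqref{eq:expand} gives
\[
\ip z{\Sigma_j(u)z}=\sum_{S\subseteq I_j}m^{-|S|}\sum_k\fro{T_k[u,z]_S}^2 .
\]
The term $S=\emptyset$ is $\ip z{V(u)z}$. Every other term lies in $[0,\delta]$, by Lemma~\ref{lem:params}(c) and \eqref{eq:numbers}. This proves the bound on $N_j(u)$. The three consequences follow from $d\delta=m/\delta\ge1$ and $d\delta^2=m\ge1$.

For (b), note that $\omega_j+\omega_j'$ has entries of variance $2/m$. This multiplies the term $S$ in the same expansion by $2^{|S|}$.

For (c), let $\emptyset\ne S\subseteq I_j$ and let $y_i$, $i\in S$, be unit vectors. The value of $\partial_SQ(u)$ on these vectors is $\E[Q(u^\eps)\prod_{i\in S}\eps_i]$, where $u^\eps$ has $\eps_iy_i$ in slot $i\in S$ and agrees with $u$ elsewhere. Since $u^\eps\in\B$, we get $\inj{\partial_SQ(u)}2\le\sup_\B|Q|$, and so $\fro{\partial_SQ(u)}^2\le d^{|S|-1}\sup_\B Q^2$. By \eqref{eq:numbers}, each of the $2^s$ terms in \eqref{eq:expand} is at most $\sup_\B Q^2$.
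\end{proof}

We now introduce the auxiliary variables. Let $\mathcal X_j$ and $\mathcal Y_j$ be the spaces of multi-affine functions of the $s$ vectors in the slots $I_j$, with values in $\R^d$ and $\R^n$ respectively. Give both the inner product of $L^2(\omega_j)$. Put $\mathcal X=\mathcal X_1\oplus\mathcal X_2$ and $\mathcal Y=\mathcal Y_1\oplus\mathcal Y_2$. These spaces have dimension $d^{O(r)}$. In both uses of Theorem~\ref{thm:smooth} below, the factor in front is therefore $\lesssim_rL$.

For $\xi=(\xi_1,\xi_2)\in\mathcal X$ and $\beta=(\beta_1,\beta_2)\in\mathcal Y$, define
\[
P_k(u,\xi)=\sum_{j=1}^2\E\ip{F_k(u+\omega_j)}{\xi_j(\omega_j)},\qquad
Z(u,\beta)=\sum_{j=1}^2\E\sum_k\beta_{j,k}(\omega_j)\,F_k(u+\omega_j).
\]
Both are multi-affine in $u$ and linear in the second argument. For fixed $u$, define $J_u:\mathcal X\to\mathcal Y$ by the first formula below. Its adjoint is given by the second:
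\begin{equation}\label{eq:J}
(J_u\xi)_j(\omega)=\big(P_k(u+\omega,\xi)\big)_{k\le n},\qquad(J_u^*\beta)_j(\omega)=Z(u+\omega,\beta).
\end{equation}
Indeed, both $\ip\beta{J_u\xi}$ and $\ip{J_u^*\beta}\xi$ equal
\[
\sum_{j,l=1}^2\E\sum_k\beta_{j,k}(\omega_j)\ip{F_k(u+\omega_j+\omega_l')}{\xi_l(\omega_l')}.
\]
For $g\in\R^n$, let $\bar g=(g,0)\in\mathcal Y$, where $g$ is read as a constant function. Averaging a multi-affine function over the noise does not change it, so
\begin{equation}\label{eq:gbar}
Z(u,\bar g)=F_g(u),\qquad\ip{\bar g}{J_u\xi}=\sum_kg_kP_k(u,\xi).
\end{equation}
By Cauchy--Schwarz and Lemma~\ref{lem:noise}(a), we also have
\begin{equation}\label{eq:Zbound}
\|Z(u,\beta)\|\le\sum_{j=1}^2\|\beta_j\|\,\|\Sigma_j(u)\|^{1/2}\lesssim_r\|\beta\|\qquad(u\in\B).
\end{equation}

The next lemma says that, at every $u$, a small correction to $\bar g$ makes the noise in $F_g(u)$ small for both groups at once.

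\begin{lemma}[Correction]\label{lem:correct}
There is a continuous function $K:\R^n\to[1,\infty)$ with $\E K(g)\lesssim_rL$ and the following property. For all $g\in\R^n$ and $u\in\B$ there is $\beta\in\mathcal Y$ with
\begin{equation}\label{eq:correct}
\|\beta\|^2+\delta\,\|J_u^*(\bar g-\beta)\|^2\le K(g)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
\U=\big\{(u,\xi)\in\B\times\mathcal X:\ \|J_u\xi\|^2+\delta^{-1}\|\xi\|^2\le1\big\},\qquad K(g)=1+\sup_{(u,\xi)\in\U}\sum_kg_kP_k(u,\xi).
\]
Apply Theorem~\ref{thm:smooth} with blocks $x_1,\dots,x_{2s}$ of radius $1$ and $\xi_1,\xi_2$ of radius $\sqrt\delta$. Group $j$ consists of the slots $I_j$ and the block $\xi_j$. The gradient of $P_k(u,\xi)$ in $\xi_j$ is the function $F_k(u+\cdot)\in\mathcal X_j$. Hence the sum of second moments for group $j$ is
\[
\sum_k\E P_k(u+\omega_j,\xi)^2+\frac\delta m\sum_k\E\|F_k(u+\omega_j+\omega_j')\|^2\le\|J_u\xi\|^2+\frac\delta m\,2^s\Tr\Sigma_j(u)\lesssim_r1 .
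\]
Here we used \eqref{eq:J} and Lemma~\ref{lem:noise}(a),(b). Thus $\E K(g)\lesssim_rL$.

Now fix $g$ and $u$, and set
\[
\xi=(J_u^*J_u+\delta^{-1}I)^{-1}J_u^*\bar g,\qquad\beta=J_u\xi .
\]
Then $J_u^*(\bar g-\beta)=\xi/\delta$, so the left side of \eqref{eq:correct} equals
\[
\Theta:=\|J_u\xi\|^2+\delta^{-1}\|\xi\|^2=\ip{\bar g}{J_u\xi}.
\]
If $\Theta>0$, then $(u,\xi/\sqrt\Theta)\in\U$. By \eqref{eq:gbar}, this gives $\Theta\le K(g)\sqrt\Theta$.
\end{proof}

\begin{lemma}[Decoupled process]\label{lem:decoupled}
For every fixed $h\in\R^n$,
\[
\E_g\sup_{u\in\B}\ip{F_g(u)}{F_h(u)}\ \lesssim_r\ L\big(M(h)+K(h)\big)+K(h)\,\E M(g).
\]
\end{lemma}

\begin{proof}
Write $K=K(h)$ and define
\[
R_k(u,u',\beta)=\ip{F_k(u)}{Z(u',\bar h-\beta)}.
\]
This function is multi-affine in the $4s+2$ blocks of $(u,u',\beta_1,\beta_2)$. Let $\U_h$ be the set of triples $(u,u,\beta)$ such that $u\in\B$ and \eqref{eq:correct} holds with $h$ in place of $g$. By Lemma~\ref{lem:correct}, every $u\in\B$ occurs in such a triple. By \eqref{eq:gbar}, $F_h(u)=Z(u,\bar h-\beta)+Z(u,\beta)$. Hence \eqref{eq:Zbound} yields
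\begin{equation}\label{eq:split}
\sup_{u\in\B}\ip{F_g(u)}{F_h(u)}\le\sup_{\U_h}\sum_kg_kR_k+C_r\,K\,M(g)
\end{equation}
for a constant $C_r$ depending only on $r$.

We apply Theorem~\ref{thm:smooth} to the $R_k$ on $\U_h$. The blocks of $u$ and $u'$ have radius $1$, and $\beta_1,\beta_2$ have radius $K$. Group $j$ consists of the slots $I_j$ of $u$, the slots $I_j$ of $u'$, and $\beta_j$. Denote their independent perturbations by $\omega_j$, $\omega_j'$ and $\eta$.

Fix $(u,u,\beta)\in\U_h$ and put $Y=Z(u+\omega_j',\bar h-\beta)$. The perturbed function is
\[
\ip{F_k(u+\omega_j)}{\,Y-Z(u+\omega_j',\eta)}.
\]
Given $\omega_j'$, the vector $Z(u+\omega_j',\eta)$ is centered with covariance $\frac{K^2}m\Sigma_j(u+\omega_j')$. Averaging first over $\omega_j$ and then over $\eta$, we find that the sum of second moments is
\[
\E\ip Y{V(u)Y}+\E\ip Y{N_j(u)Y}+\frac{K^2}m\Tr\big(\Sigma_j(u)\,\E\,\Sigma_j(u+\omega_j')\big).
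\]
We bound the three terms, starting from the last.

By Lemma~\ref{lem:noise}(a),(b), the third term is at most $2^s\frac{K^2}m\Tr\Sigma_j(u)^2\lesssim_rK^2$.

By Lemma~\ref{lem:noise}(a), \eqref{eq:J} and \eqref{eq:correct}, the second term is at most
\[
2^s\delta\,\E\|Y\|^2\le2^s\delta\,\|J_u^*(\bar h-\beta)\|^2\le2^sK^2 .
\]

The first term equals $\sum_k\E\ip{F_k(u)}Y^2$. Apply Lemma~\ref{lem:noise}(c) to each function $u'\mapsto\ip{F_k(u)}{Z(u',\bar h-\beta)}$. Together with \eqref{eq:gbar} and \eqref{eq:Zbound}, this bounds the first term by
\[
2^s\,\Tr V(u)\,\sup_{u'\in\B}\|Z(u',\bar h-\beta)\|^2\lesssim_r\big(M(h)+K\big)^2 .
\]

Theorem~\ref{thm:smooth} now gives $\E_g\sup_{\U_h}\sum_kg_kR_k\lesssim_rL(M(h)+K)$. Combine this with \eqref{eq:split}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:euclid} for odd $r$]
Let $h$ be an independent copy of $g$. For $u\in\B$ we have $\E\|F_h(u)\|^2=\Tr V(u)\le1$. By Jensen's inequality,
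\[
\E M(g)^2\le1+\E\sup_{u\in\B}\big(\|F_g(u)\|^2-\|F_h(u)\|^2\big)=1+\E\sup_{u\in\B}\ip{F_{g-h}(u)}{F_{g+h}(u)}.
\]
The pair $(g-h,g+h)$ has the law of $\sqrt2\,(g,h)$. So the last expectation is $2\,\E\sup_u\ip{F_g(u)}{F_h(u)}$. Average Lemma~\ref{lem:decoupled} over $h$ and use $\E K(h)\lesssim_rL$ to get
\[
(\E M)^2\le\E M^2\lesssim_rL^2+L\,\E M .
\]
Therefore $\E M\lesssim_rL=d^{\frac12-\frac1r}\sqrt{\log d}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:type}}\label{sec:typeproof}

Kahane's inequality and the comparison of Rademacher with Gaussian averages \cite[Chapter 4]{LT91} give
\[
\Big(\E\Big\|\sum_k\eps_kT_k\Big\|_{\mathcal I_p}^2\Big)^{1/2}\lesssim\E\inj Tp .
\]
Let $\tau^2=\sum_k\inj{T_k}p^2$. By Lemma~\ref{lem:params}(b),
\[
\sigma_{q,p}^{1/q}\sigma_{0,p}^{1-1/q}\lesssim_rd^{\max\{\frac1p-\frac1{2q},\,0\}}\,\tau .
\]
The exponent is nondecreasing in $q$, so Theorem~\ref{thm:main} yields
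\[
\CC_{r,p}(d)\lesssim_rd^{\frac12-\frac1{\max\{p,\,2\lceil r/2\rceil\}}}\sqrt{\log d}.
\]
This covers every case except $p=2$ with $r$ odd. That case follows from Theorem~\ref{thm:euclid} and $\sigma_{1,2}\le\tau$.

The lower bound is that of \cite{BGJLR}. The $d$ tensors $T_k=e_1^{\otimes(r-1)}\otimes e_k$ have norm one, and every signed sum of them has norm $d^{1-1/p}$.\qed

\section{Open Problems and Further Related Directions}

\subsection{Locally Decodable Codes and the Range of Parameters}

Fix $\gamma>0$. Call $c:\{\pm1\}^n\to\{\pm1\}^d$ a \emph{normal $r$-query code} if for each $k$ there are at least $\gamma d$ disjoint $r$-sets $E\subseteq[d]$ with $\E[\eps_k\prod_{i\in E}c(\eps)_i]\ge\gamma$. Every locally decodable code with constant parameters can be put in this form, at the cost of a constant factor in the length \cite[Fact 5.3]{BGJLR}.

The best bound we know for such codes is $n\le d^{1-2/r}\operatorname{polylog}d$ \cite{KW04,BHKL24,JM24}. In the other direction, Efremenko \cite{Efr09} constructs $3$-query codes with $\log\log d=O(\sqrt{\log n\log\log n})$. For these, $n$ exceeds every power of $\log d$.

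\begin{prop}\label{prop:ldc}
Let $r\ge3$, $p\ge2r$ and $1\le q_0<\lceil r/2\rceil$. Suppose that \eqref{eq:main} holds with the maximum restricted to $q\le q_0$ and with $\sqrt{\log d}$ replaced by some power of $\log d$. Then every normal $r$-query code satisfies $n\le d^{1-1/q_0}\operatorname{polylog}d$. In particular, the supposition is false for $q_0=1$.
\end{prop}

\begin{proof}
Order each of the sets $E=(i_1,\dots,i_r)$ belonging to $k$, and let $T_k$ be the sum of the corresponding tensors $e_{i_1}\otimes\cdots\otimes e_{i_r}$. The sets are disjoint, so H\"older's inequality gives
\[
\sigma_{0,p}^2\le nd^{2-2r/p},\qquad\sigma_{q,p}^2\le nd^{1-2(r-q)/p}\quad(q\ge1).
\]
The supposed inequality then bounds $\E\inj Tp$ by $\sqrt n\,d^{1-\frac rp}\,d^{\frac12-\frac1{2q_0}}\operatorname{polylog}d$. On the other hand, inserting $d^{-1/p}c(\eps)$ in every slot shows that
\[
\E\inj Tp\gtrsim\E\Big\|\sum_k\eps_kT_k\Big\|_{\mathcal I_p}\ge\gamma^2nd^{1-\frac rp}.
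\]
Comparing the two bounds proves the first claim.

A normal $3$-query code becomes a normal $r$-query code after appending $(r-3)d$ coordinates equal to $1$ and using them to enlarge the sets. So Efremenko's codes rule out $q_0=1$.
\end{proof}

Thus the range of $q$ in Theorem~\ref{thm:main} cannot be shortened for $r=3,4$. For larger $r$ we have $1/q_0>2/r$, so any shortening would improve the bound for codes by a power of $d$.

\subsection{The Remaining Cases}

The weak conjecture is now open only for odd $r$ and $2<p<r+1$. This range includes $p=r$, the case that would recover the bounds of \cite{BHKL24,JM24}. The argument of Section~\ref{sec:odd} relies on the spectral bound for $N_j(u)$ in Lemma~\ref{lem:noise}, and we have no adequate substitute for it when $p>2$.

The strong conjecture is open for $p<2\lceil r/2\rceil$. Its first Euclidean instance asks whether $\CC_{3,2}(d)$ is bounded by a power of $\log d$. Theorem~\ref{thm:type} gives $d^{1/6}\sqrt{\log d}$.

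\end{document}
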